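# Precise Estimates for the Heat Kernel on Sol

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the heat kernel $p_t$ of the Thurston geometry Sol up to a multiplicative constant, at all times and all points. Let $d$ be the distance from the identity, $z$ the height, and $W$ an explicit function equal to $\frac12(d+|z|)+O(1)$. For $t\le W^2$ the kernel is comparable to $Q_t\,e^{-W-d^2/4t}$. For $t\ge W^2$ it is comparable to $Q_t'\,e^{-\omega-\pi^2t/\omega^2}$, where $\omega=\max\{W,(2\pi^2t)^{1/3}\}$. The corrections $Q_t$ and $Q_t'$ are explicit, and the estimates are uniform across the cut locus and at conjugate points.

## 1. Introduction

There are few noncompact spaces whose heat kernel is known everywhere up to a constant factor. They include the hyperbolic spaces [DM], the other symmetric spaces of noncompact type [AJ, AO], and the Heisenberg groups with their sublaplacians [Li]. Between the nilpotent and the semisimple examples lie the amenable unimodular Lie groups of exponential growth, on which the heat kernel decays like $e^{-ct^{1/3}}$. The simplest of these is Sol, one of Thurston's eight geometries. To our knowledge, matching off-diagonal bounds have not been found for any group of this class.

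Theorems 4.1 and 4.2 supply such bounds for Sol. They have the form
$$
p_t\asymp Q_t\,e^{-W-d^2/4t}\quad(t\le W^2),\qquad p_t\asymp Q_t'\,e^{-\omega-\pi^2t/\omega^2}\quad(t\ge W^2),
$$
with no further restriction on the time or the point.

The general theory gives considerably less. For $t\ge1$ it yields
$$
p_t(o)\ge ce^{-Ct^{1/3}},\qquad p_t(g)\le C\exp\big(-ct^{1/3}-c\,d(g)^2/t\big),
$$
where $o$ is the identity; see [VSC, CGP]. These bounds do not determine the constants in the exponent.

For Sol itself, limit theorems for Brownian motion are proved in [BSW], and the cut locus is found in [CS]. The closest predecessor of our result concerns a discrete relative of Sol. For a random walk on the lamplighter group, Revelle [Re] obtained the return asymptotics $c_1n^{1/6}e^{-c_2n^{1/3}}$, together with off-diagonal estimates identifying where the transition probability is comparable to the return probability. There the transition probability is exactly an exponential moment of the range of a one-dimensional walk. In Section 7 we show that a similar description holds on Sol, up to constants, when $t\gtrsim W$. For smaller $t$ the exact distance and the conjugate points matter, and a different argument is required.

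Besides standard facts about Brownian motion and local heat kernel asymptotics, the proof uses two quoted results: the description of the cut locus in [CS] and the estimate for the hyperbolic plane in [DM].

## 2. The group Sol

Sol is the group $G=\mathbb R^3$ with product and left-invariant metric
$$
(x,y,z)(x',y',z')=(x+e^zx',\,y+e^{-z}y',\,z+z'),\qquad e^{-2z}dx^2+e^{2z}dy^2+dz^2 .
$$
Its volume is Lebesgue measure. The coordinates $(x,z)$ and $(y,-z)$ each map $G$ onto the hyperbolic plane $e^{-2h}d\xi^2+dh^2$. In that plane, the distance $\ell$ from $(0,h)$ to $(\xi,h')$ satisfies
$$
2\cosh\ell=(\xi^2+e^{2h}+e^{2h'})\,e^{-h-h'}.\tag{2.1}
$$

**Notation 2.1.** For $g=(x,y,z)$, let $d=d(o,g)$, $z_\pm=\max\{\pm z,0\}$, and
$$
u=\log(2+|x|e^{-z_+}),\qquad v=\log(2+|y|e^{-z_-}),\qquad W=|z|+u+v .
$$
We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

The sign changes of $x$ and $y$, the map $(x,y,z)\mapsto(y,x,-z)$, and inversion all preserve $d$, $|z|$, the heat kernel, and the unordered pair $\{u,v\}$. They also preserve the function $\sigma$ defined in (3.2). In proving the estimates we may therefore assume
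$$
x,y,z\ge0,\qquad u\ge v .
$$

## 3. Riemannian geometry

Let $\mathcal P$ be the space of continuous $\gamma:[0,1]\to\mathbb R$ with $\gamma(0)=0$ and $\gamma(1)=z$. The supremum norm is written $\|\cdot\|$. Put $a_I^\pm(\gamma)=\int_Ie^{\pm2\gamma}$, omitting $I$ when $I=[0,1]$. Minimizing the energy of a curve over its horizontal components gives
$$
d^2=\min_{\gamma\in\mathcal P}\Big(\int_0^1\dot\gamma^2+\frac{x^2}{a^+}+\frac{y^2}{a^-}\Big),\tag{3.1}
$$
and the minimizers are the heights of the minimizing geodesics.

For a unit vector $V=(\xi,\eta,\zeta)$ at $o$, put $k=|\xi\eta|$ and
$$
\Lambda(k)=\pi\big/\operatorname{AGM}\big(\sqrt k,\tfrac12\sqrt{1+2k}\big),\qquad \Lambda(0)=\infty,
$$
where AGM is the arithmetic-geometric mean. The following collects the Main Theorem, the Cut Locus Theorem and the Reciprocity Lemma of [CS].

**Theorem 3.1** (Coiculescu–Schwartz). *The geodesic with initial velocity $V$ minimizes exactly up to length $\Lambda(k)$. If $\xi,\eta>0$, then at that length it is at a point of the form $H\cdot(\sqrt{\eta/\xi},\sqrt{\xi/\eta},0)$ and has velocity $V$ again.*

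*If $\zeta\neq0$, this point is not conjugate to $o$, and it is reached by exactly two minimizers, with velocities $(\xi,\eta,\pm\zeta)$. If $\zeta=0$, it is conjugate to $o$ and the minimizer is unique.*

Let $\Gamma$ be the set of endpoints with $\zeta=0$, for all signs of $\xi$ and $\eta$. We regard it as a subset of the Euclidean plane $z=0$, and define
$$
\sigma(g)=\min\Big\{1,\ \operatorname{dist}\big((e^{-z/2}x,e^{z/2}y),\Gamma\big)+|z|^{2/3}\Big\}.\tag{3.2}
$$

**Lemma 3.2.** *Write $(\xi,\eta)=\sqrt{1-\zeta^2}\,(\cos\theta,\sin\theta)$, with $0<\theta<\pi/2$.*

1. *The endpoint in Theorem 3.1 is a smooth function $g(\theta,\zeta^2)$, with invertible differential as a map of $(\theta,\zeta^2)$ into the plane.*
2. *For $\zeta=0$, the final velocity is not tangent to $\Gamma$.*
3. *$\Gamma$ consists of four smooth curves, with ends asymptotic to the lines $|x|=2$ and $|y|=2$. It is the boundary in the plane of the set of points having two minimizers.*

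*Proof.* The first variation formula gives $d\Lambda=\xi\,dx+\eta\,dy=2\sqrt k\,dH$. So $H$ depends only on $k$, and $H'=\Lambda'/(2\sqrt k)<0$. Since
$$
g=H(k)(\sqrt{\tan\theta},\sqrt{\cot\theta},0),\qquad k=(1-\zeta^2)\sin\theta\cos\theta,
$$
item 1 follows. At $\zeta=0$,
$$
\eta\,\partial_\theta x-\xi\,\partial_\theta y=\frac{H}{\sqrt k}\Big(\frac1{2k}-(\xi^2-\eta^2)^2\frac{H'}H\Big)>0,
$$
which is item 2. The logarithmic expansion of the AGM gives $\Lambda'(k)\sim-2/k$ as $k\to0$, so $\sqrt k\,H\to2$. Item 3 follows from this and the formula for $g$. ∎

## 4. The Laplacian and heat kernel estimates

The Laplacian of $G$ is $\Delta=e^{2z}\partial_x^2+e^{-2z}\partial_y^2+\partial_z^2$, and the heat kernel is $p_t=e^{t\Delta}\delta_o$. Put $N(\xi,s)=(4\pi s)^{-1/2}e^{-\xi^2/4s}$. Let $b$ be a standard Brownian bridge on $[0,1]$, and let $\mathbf W_t$ be $N(z,t)$ times the law of the path $\tau\mapsto z\tau+\sqrt{2t}\,b(\tau)$.

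Given the height process, the horizontal coordinates of Brownian motion on $G$ are independent Gaussians (compare [BSW]). Hence
$$
p_t(g)=\int_{\mathcal P}N(x,ta^+)\,N(y,ta^-)\,d\mathbf W_t .\tag{4.1}
$$

Our two main theorems follow. The implicit constants in both are absolute.

**Theorem 4.1.** *Suppose $0<t\le W^2$, and put $\nu=W/t$. Then*
$$
p_t(g)\asymp\frac{\nu^2}{\sqrt t\,(1+\nu)}\cdot\frac{\min\{1,\nu(|z|+u)\}\,\min\{1,\nu(|z|+v)\}}{\big(\sigma(g)+(1+\nu)^{-1/2}\big)^{1/2}}\;e^{-W-d^2/4t}.\tag{4.2}
$$

**Theorem 4.2.** *Suppose $t\ge W^2$. Put*
$$
w_*=(2\pi^2t)^{1/3},\qquad\omega=\max\{W,w_*\},\qquad\delta=\frac{\omega}{\omega-w_*+\sqrt\omega},
$$
$$
P(r)=r\,(|z|+u+r)(|z|+v+r)\Big(1+\frac{t(u+r)}{\omega^3}\Big)\Big(1+\frac{t(v+r)}{\omega^3}\Big).
$$
*Then*
$$
p_t(g)\asymp\delta\,\omega^{-5}\,P(\omega-W+\delta)\;e^{-\omega-\pi^2t/\omega^2}.\tag{4.3}
$$

A consequence is the analogue for Sol of Revelle's threshold.

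**Corollary 4.3.** *For $t\ge1$ we have $p_t(o)\asymp t^{1/6}\exp\big(-\frac32(2\pi^2t)^{1/3}\big)$. If $t\to\infty$ and $g=g(t)$, then $p_t(g)/p_t(o)$ stays bounded away from zero if and only if $\limsup W/w_*<1$.*

*Proof.* Let $t$ be large. If $W\le w_*$, then (4.3) reads $p_t(g)\asymp\sqrt{w_*}\,e^{-3w_*/2}\,w_*^{-5}P(sw_*)$ with $s=1-W/w_*+w_*^{-1/2}$. Here $s^5\lesssim w_*^{-5}P(sw_*)\lesssim s$. If $W\ge w_*$, the theorems give $p_t(g)\lesssim e^{-3w_*/2}$. ∎

To prove the theorems it suffices to show that every sequence of pairs $(t,g)$ has a subsequence along which the two sides are comparable. From now on we work along a sequence, pass to subsequences freely, and usually omit the index. Constants may depend on the sequence. There are three cases:

- $t\to0$ and $g$ converges (Section 5);
- $W\to\infty$ and $\nu\to\infty$ (Section 6);
- $\nu$ is bounded (Section 7).

In the first two cases the assertion is
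$$
p_t(g)\asymp t^{-3/2}\,W\,(\sigma+\nu^{-1/2})^{-1/2}\,e^{-W-d^2/4t}.\tag{4.4}
$$

## 5. Laplace's method

**Proposition 5.1.** *If $t\to0$ and $g\to g_0$, then (4.4) holds.*

The factor involving $\sigma$ comes from the following lemma, which is used again in Section 6.

**Lemma 5.2.** *Let $\varphi_n(r,a,z)\to\varphi$ in $C^5$ near $0\in\mathbb R^3$. Suppose that $\varphi_n(r,a,0)$ is even in $r$, that $\partial_r^2\varphi_n(0)=0$, and that at the origin*
$$
\partial_r^4\varphi>0,\qquad\partial_a\partial_r^2\varphi\ne0,\qquad\partial_z\partial_r\varphi\neq0.\tag{5.1}
$$
*Let $(a_n,z_n)\to0$, $\lambda_n\to\infty$ and $f_n=\varphi_n(\cdot,a_n,z_n)$. Then for small fixed $r_0>0$,*
$$
\int_{-r_0}^{r_0}e^{-\lambda_n(f_n-\min f_n)}\,dr\asymp\lambda_n^{-1/2}\big(|a_n|+|z_n|^{2/3}+\lambda_n^{-1/2}\big)^{-1/2}.
$$

*Proof.* We have $f_n''''\asymp1$ on the interval, and by evenness $f_n'''$ vanishes at some $r_n=O(z_n)$. For certain $c_1,c_2\neq0$,
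$$
f_n''(r_n)=(c_1+o(1))a_n+O(z_n),\qquad f_n'(r_n)=(c_2+o(1))z_n .
$$
Put $\varrho=|f_n''(r_n)|^{1/2}+|f_n'(r_n)|^{1/3}+\lambda_n^{-1/4}$. We must show that the integral is comparable to $\lambda_n^{-1/2}\varrho^{-1}$.

The functions $\varrho^{-4}\big(f_n(r_n+\varrho s)-f_n(r_n)\big)$ are bounded below by $cs^4-C$. Along a subsequence they converge in $C^2_{\rm loc}$ to $c's^4+\alpha s^2+\beta s$, with $c'>0$. If $\lambda_n\varrho^4$ is bounded, the integral is $\asymp\varrho\asymp\lambda_n^{-1/2}\varrho^{-1}$.

If $\lambda_n\varrho^4\to\infty$, then $(\alpha,\beta)\ne0$. A quartic with a degenerate minimum has the form $c'(s-s_0)^4+c''$, so all minima of our limit are nondegenerate. The integral is then $\asymp\varrho(\lambda_n\varrho^4)^{-1/2}$. ∎

*Proof of Proposition 5.1.* The case $g_0=o$ is classical. Otherwise we use Molchanov's midpoint method [Mo, NS]. Let $E(m,g)=2d(o,m)^2+2d(m,g)^2$, and let $U$ be a small neighborhood of the midpoints of the minimizers from $o$ to $g_0$. The semigroup property and the local expansion of the heat kernel give
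$$
p_t(g)\asymp t^{-3}\int_Ue^{-E(m,g)/4t}\,dm\tag{5.2}
$$
for small $t$ and $g$ near $g_0$. Here $\min_mE=d^2$.

Differentiate the identity $\partial_mE(\exp\frac12Y,\exp Y)=0$ in $Y$. The mixed Hessian $\partial_g\partial_mE$ and $d\exp_{Y/2}$ are invertible, so $\operatorname{Hess}_mE$ equals $d\exp_Y$ up to invertible factors. If $g_0\notin\Gamma$, Theorem 3.1 therefore shows that the one or two minima in (5.2) are nondegenerate. Then $p_t\asymp t^{-3/2}e^{-d^2/4t}$, which is (4.4).

Now let $g_0=g(\theta_0,0)=\exp Y_0\in\Gamma$. Let $m(\zeta)$ be the midpoint of the minimizer with parameters $(\theta_0,\zeta)$. By Lemma 3.2, $d\exp_{Y_0}$ has rank two, and the null space of the Hessian is spanned by $m'(0)$.

For $g=(x,y,0)$, the isometry $(x',y',z')\mapsto(x-x',y-y',z')$ exchanges $o$ and $g$. When $g=g(\theta_0,\zeta^2)$ it also exchanges $m(\zeta)$ and $m(-\zeta)$, so $m'(0)$ is horizontal. Write $m=(x/2+r_1,y/2+r_2,h)$, and let $r$ be one of $r_1,r_2$ with $dr(m'(0))\neq0$. Minimizing $E$ over the other two coordinates gives a smooth function $\varphi(r,g)$, even in $r$ when $z=0$, and
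$$
p_t(g)\asymp t^{-2}\int_{-r_0}^{r_0}e^{-\varphi(r,g)/4t}\,dr .
$$
Moreover $\varphi_{rr}(0,g)=0$ on $\Gamma$. We check the three conditions in (5.1) at $(0,g_0)$.

First, the gradient of $\varphi_r$ in $g$ is a nonzero multiple of $\partial_g\partial_mE\cdot m'(0)\neq0$. Its horizontal part vanishes by evenness, so $\varphi_{rz}\ne0$.

Second, a conjugate point of multiplicity one is a simple zero of $\det d\exp$ along the ray [Wa]. Thus $\varphi_{rr}$ has nonzero derivative along the critical points corresponding to $(1+s)Y_0$. Since $\varphi_{rrr}(0,g_0)=0$ and the final velocity is horizontal, the horizontal gradient of $\varphi_{rr}(0,\cdot)$ is nonzero. It is normal to $\Gamma$.

Third, at $g=g(\theta_0,\zeta^2)$ there is a critical point with $|r|\asymp|\zeta|$, so
$$
\varphi_{rr}(0,g)+\tfrac16\varphi_{rrrr}(0,g)\,r^2=O(r^4).
$$
By Lemma 3.2(1), $|\varphi_{rr}(0,g)|\asymp\zeta^2$. Hence $\varphi_{rrrr}(0,g_0)\ne0$, and it is positive because $r=0$ is a minimum.

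We now apply Lemma 5.2 with $\lambda=1/4t$, taking $a$ to be the signed distance to $\Gamma$ in (3.2) and freezing the coordinate along $\Gamma$. This gives (4.4). ∎

## 6. Hyperbolic approximation

**Proposition 6.1.** *If $W\to\infty$ and $\nu\to\infty$, then (4.4) holds. Moreover, on all of $G$,*
$$
d=2W-|z|+O(1).\tag{6.1}
$$

Coarse distance formulas of this kind are known [Fe]; here (6.1) comes out of the proof.

We shall cut the time interval into pieces on each of which only one horizontal coordinate moves appreciably. This leads to a model made of hyperbolic heat kernels. The resulting error in the energy is exponentially small in $W$. It cannot simply be discarded, because $t$ may be much smaller still. Lemma 6.4 shows that, up to a bounded factor, its only effect is to shift the minimum energy.

Assume that $(u,v,z)/W\to(\bar u,\bar v,\bar z)$, and put $\bar L=\bar z+2\bar u+2\bar v$. Call a quantity *negligible* if it is $O\big(\exp(-(\bar L^2+\eta)W^2/4t)\big)$ for some $\eta>0$. Factors $e^{CW}$ and $t^{\pm C}$ are $e^{o(W^2/t)}$ and do not affect this property. Once (6.1) is known, negligible terms may be ignored in (4.4).

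Consider paths from $0$ to $\bar z$ that reach both $-\bar v$ and $\bar z+\bar u$. Their energy is at least $\bar L^2$. Equality holds only for the following constant-speed *zigzags*:
$$
\chi^\downarrow:\ 0\to-\bar v\to\bar z+\bar u\to\bar z,\qquad\text{and, if }\bar z=0,\quad\chi^\uparrow:\ 0\to\bar u\to-\bar v\to0 .
$$
The *$\rho$-tube* of a zigzag $\chi$ is $\{\gamma\in\mathcal P:\|\gamma-W\chi\|<\rho W\}$.

**Lemma 6.2.** *Suppose that*
$$
0\le F(\gamma)\le e^{o(W^2/t)}\exp\Big(3\|\gamma\|-\frac{x^2e^{-2\max\gamma}+y^2e^{2\min\gamma}}{8t}\Big).
$$
*For every $\rho>0$, the $\mathbf W_t$-integral of $F$ outside the $\rho$-tubes is negligible.*

*Proof.* Since $t\le W$, each moment of $e^{\|\gamma\|}$ under the bridge law is $e^{O(W)}$. If $\max\gamma<(\bar z+\bar u-\varepsilon)W$, then $\bar u>0$ and $x^2e^{-2\max\gamma}\ge e^{\varepsilon W}$. Such paths contribute negligibly, and so do those with $\min\gamma>(-\bar v+\varepsilon)W$.

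For small $\varepsilon$, the remaining paths outside the tubes, divided by $W$, lie in a closed set on which the energy exceeds $\bar L^2$ by a fixed amount. This follows from the compactness of sets of bounded energy. Schilder's theorem [Sc] and Hölder's inequality finish the proof. ∎

We now define the model, in two cases.

*One cut.* Suppose $\bar z+\bar v>0$, and fix a zigzag. Let $F$ be the integrand of (4.1). Cut $[0,1]$ at the time when the zigzag is halfway along the leg joining its two extremes. Define $\tilde F$ by restricting the integral $a^+$ to the subinterval containing the maximum, and $a^-$ to the other.

*Two cuts.* Suppose $\bar z=\bar v=0$. The only zigzag is then the tent $0\to1\to0$. By the convolution rule for $N$, the integrand of (4.1) equals $\int_{\mathbb R}F\,e^{-z}dr$, where
$$
F=N\big(y-e^{-z}r,\ ta^-_{[0,1/2]}\big)\;N(x,ta^+)\;N\big(e^{-z}r,\ ta^-_{[1/2,1]}\big).
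$$
Define $\tilde F$ by restricting the three integrals to $[0,\frac14]$, $[\frac14,\frac34]$ and $[\frac34,1]$ respectively.

For any $\varepsilon>0$, the range $|r|>e^{\varepsilon W}$ contributes negligibly to $p_t$. Indeed, by Lemma 6.2 we may restrict to the $\varepsilon/4$-tube, where $a^-\le e^{\varepsilon W/2}$, while $|e^{-z}r|\ge e^{3\varepsilon W/4}$. We therefore keep $|r|\le e^{\varepsilon W}$, with $\varepsilon$ small compared with $\rho$. All estimates below are uniform in such $r$.

In either case let $q\in\{2,3\}$ be the number of Gaussian factors. Write
$$
F=(4\pi t)^{-q/2}Ae^{-\Psi/4t},\qquad S=\int\dot\gamma^2+\Psi .
$$
Here $\Psi$ is a sum of $q$ terms $\xi^2/a^\pm_I$, and $A$ is the product of the corresponding $(a_I^\pm)^{-1/2}$. Define $\tilde A,\tilde\Psi,\tilde S$ in the same way. Both $F$ and $\tilde F$ satisfy the hypothesis of Lemma 6.2.

There is $\kappa>0$, independent of small $\rho$, such that on the $\rho$-tube each discarded part of an integral $a_I^\pm$ is $O(e^{-\kappa W})$ times the part retained. Also $\Psi,\tilde\Psi\lesssim e^{7\rho W}$ there. These bounds persist under complex perturbations of $\gamma$ of norm less than $1/2$. Put $Q=e^{8\rho W}$. Given any $M$, Cauchy's estimates show that for $\rho$ small enough,
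$$
\|D^k\Psi\|,\ \|D^k\tilde\Psi\|\le Q,\qquad\|D^k(\Psi-\tilde\Psi)\|\le Q^{-M}\qquad(0\le k\le7)\tag{6.2}
$$
on the tube. Moreover $A\asymp\tilde A$ there, and $\log\tilde A$ is 3-Lipschitz. We fix a large $M$, then $\rho$, then $\varepsilon$.

Let $h$ denote the height or heights of $\gamma$ at the cuts. Each factor of $\tilde F$ describes a displacement in a hyperbolic plane, of some length $\ell_i(h)\asymp W$. Let $\mathcal H$ be the box of heights allowed by the tube. By (2.1), the $\ell_i$ are given on $\mathcal H$ by the following table, up to $O(e^{-\kappa W})$ in $C^2$ (we decrease $\kappa$ as needed).

| Model | Lengths $\ell_i$ | Sign |
|---|---|---|
| one cut, $\chi^\downarrow$ | $h+\log(1+y^2)$; $\ \log(x^2+e^{2z})-z-h$ | $-$ |
| one cut, $\chi^\uparrow$ | $\log(1+x^2)-h$; $\ h+z+\log(y^2+e^{-2z})$ | $+$ |
| two cuts | $h_1+\log(1+(y-e^{-z}r)^2)$; $\ \log x^2-h_1-h_2$; $\ h_2-z+\log(1+r^2)$ | $+$ |

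Let $L$ be the sum of the expressions in the relevant row. It does not depend on $h$.

**Lemma 6.3.** *On the $\rho$-tube, $\tilde S$ has a minimizer $\tilde\gamma$, which lies in the $\rho/8$-tube. Its minimum is $\tilde S_*=L^2+O(e^{-\kappa W})$, and*
$$
\tilde S(\gamma)\ge\tilde S_*+c\|\gamma-\tilde\gamma\|^2.\tag{6.3}
$$
*With $R=\rho W/2$ and the sign from the table, we have, up to a negligible term,*
$$
\int_{\|\gamma-\tilde\gamma\|<R}\tilde F\,d\mathbf W_t\asymp t^{-(q+1)/2}\,W^{q/2}\,e^{(\pm z-L)/2}\,e^{-\tilde S_*/4t}.\tag{6.4}
$$

*Proof.* Let $\tau_i$ be the lengths of the time intervals, and put $E(h)=\sum\ell_i(h)^2/\tau_i$. By the table, $\operatorname{Hess}E$ is comparable to the identity on $\mathcal H$. The minimum of $E$ is $L^2+O(e^{-\kappa W})$. It is attained at a point $h_*$ within $O(\varepsilon W)+o(W)$ of the center, where $\ell_i=\tau_iL+o(1)$.

Let $\gamma_h$ be the path formed by the heights of the $q$ hyperbolic geodesics. The part of $\tilde S(\gamma)$ belonging to one interval is the energy of a hyperbolic curve with height $\pm\gamma$. By the CAT(0) inequality, the energy of a curve of duration at most $1$ exceeds that of the geodesic by at least four times their squared distance at any given time. So
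$$
\tilde S(\gamma)\ge E(h)+4\|\gamma-\gamma_h\|^2 .
$$
Convexity of the hyperbolic distance gives $\|\gamma_h-\gamma_{h_*}\|\le|h-h_*|$. This proves (6.3) with $\tilde\gamma=\gamma_{h_*}$. The height of a unit-speed hyperbolic geodesic is within $\log2$ of a concave function with slopes $\pm1$, which places $\tilde\gamma$ in the $\rho/8$-tube.

Now integrate $\tilde F$ with $h$ fixed. By the Markov property, the result is a product of $q$ heat kernels of $e^{2h}\partial_\xi^2+\partial_h^2$, with the heights negated in the $y$ factors. This operator is $e^{-h/2}(\Delta_{\mathbb H^2}+\frac14)e^{h/2}$. By [DM, Theorem 3.1], its kernel at time $s$ with respect to $d\xi\,dh'$ is comparable to
$$
e^{-(h+h')/2}\,s^{-1}(1+\ell)(1+\ell+s)^{-1/2}\,e^{-\ell/2-\ell^2/4s}.
$$
The first factors cancel at the cuts, leaving $e^{\pm z/2}$. The product is thus comparable to $t^{-q}W^{q/2}e^{(\pm z-L)/2}e^{-E(h)/4t}$. Since $\sqrt t=o(W)$, its integral over $\mathcal H$ is comparable to the right side of (6.4).

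The ball in (6.4) contains the $\rho/4$-tube and is contained in $\{h\in\mathcal H\}$. The integral of $\tilde F$ outside the $\rho/4$-tubes is negligible by Lemma 6.2. If there is a second zigzag, it visits its extremes in the opposite order. Then $\tilde\Psi\ge e^{cW}$ on its tube, which is therefore negligible as well. ∎

**Lemma 6.4.** *On the $\rho$-tube, $S$ has a unique minimizer $\gamma_*$, and $\|\gamma_*-\tilde\gamma\|\lesssim Q^{-M}$. With $S_*=S(\gamma_*)$,*
$$
e^{S_*/4t}\int_{\|\gamma-\gamma_*\|<R}F\,d\mathbf W_t\ \asymp\ e^{\tilde S_*/4t}\int_{\|\gamma-\tilde\gamma\|<R}\tilde F\,d\mathbf W_t .\tag{6.5}
$$
*Furthermore $\sqrt{S_*}-L\to0$. In the case of two cuts, this convergence holds in $C^5$ when $(r,\log x,y,z)$ varies in a unit cube about its given value.*

*Proof.* By (6.2) and (6.3), minimizing sequences stay near $\tilde\gamma$, so a minimizer exists. Any minimizer satisfies
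$$
c\|\gamma_*-\tilde\gamma\|^2\le(\tilde\Psi-\Psi)(\gamma_*)-(\tilde\Psi-\Psi)(\tilde\gamma)\le Q^{-M}\|\gamma_*-\tilde\gamma\| .
$$

For $\beta$ vanishing at both endpoints with $\|\beta\|<R$, put
$$
\mathcal R(\beta)=\Psi(\gamma_*+\beta)-\Psi(\gamma_*)-D\Psi(\gamma_*)\beta,
$$
and define $\tilde{\mathcal R}$ from $\tilde\Psi$ and $\tilde\gamma$ in the same way. Then
$$
|\tilde{\mathcal R}(\beta)|\le\tfrac12Q\|\beta\|^2,\qquad|\mathcal R(\beta)-\tilde{\mathcal R}(\beta)|\lesssim Q^{1-M}\|\beta\|^2.\tag{6.6}
$$
By (6.3), $\int\dot\beta^2+\tilde{\mathcal R}(\beta)\ge c\|\beta\|^2$. Taking a convex combination with the first bound in (6.6), with $\theta=c/(2Q)$, gives
$$
(1-\theta)\int\dot\beta^2+\tilde{\mathcal R}(\beta)\ge\tfrac c2\|\beta\|^2.\tag{6.7}
$$

In particular, $D^2\tilde S(\tilde\gamma)(\beta,\beta)\ge2\theta\int\dot\beta^2$. By (6.2), $D^2S(\beta,\beta)\ge\theta\int\dot\beta^2$ on the ball of radius $\theta/(2Q)$ about $\tilde\gamma$. That ball contains all minimizers, so the minimizer is unique. Also $S_*-L^2=O(Q^{-M})$.

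In the case of two cuts, these arguments are uniform on the parameter cube, and derivatives of $\Psi$ involving the parameters are also $O(Q)$. The implicit function theorem then bounds the derivatives of $S_*$ up to order six by $Q^{C}$, with $C$ independent of $M$. For large $M$, interpolation between $C^0$ and $C^6$ gives $S_*-L^2\to0$ in $C^5$. The same follows for $\sqrt{S_*}-L$.

It remains to prove (6.5). Put $\beta=\sqrt{2t}\,b$. By the Cameron–Martin formula and the Euler–Lagrange equation, the left side equals
$$
(4\pi t)^{-(q+1)/2}\;\mathbb E\big[A(\gamma_*+\beta)\,e^{-\mathcal R(\beta)/4t};\ \|\beta\|<R\big],
$$
and similarly for the right side. Let $\mu$ be the probability measure obtained by weighting the law of $b$ with $\tilde A(\tilde\gamma+\beta)e^{-\tilde{\mathcal R}(\beta)/4t}\mathbf 1_{\|\beta\|<R}$. By (6.6), it suffices to show that
$$
\mathbb E_\mu\exp\big(\pm Q^{2-M}\|b\|^2\big)\asymp1 .
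$$
For $M\ge7$, both signs follow by Jensen's inequality from the crude bound
$$
\mathbb E_\mu\exp\big(\tfrac c{16}\|b\|^2\big)\le e^{Q^4}.\tag{6.8}
$$

To prove (6.8), note that $\tilde A$ varies by at most a factor $Q$ on the ball. Also $\mathbb E[e^{-\tilde{\mathcal R}/4t};\|\beta\|<R]\ge e^{-Q}\,\mathbb P(\|b\|<1)$.

Let $b_m$ and $\beta_m$ be the polygonal interpolations on $m=\lceil Q^3\rceil$ equal intervals. Then $\|\beta_m\|\le\|\beta\|$, and
$$
\tilde{\mathcal R}(\beta)\ge\tilde{\mathcal R}(\beta_m)-Q\|\beta\|\,\|\beta-\beta_m\| .
$$
Applying (6.7) to $\beta_m$, we obtain on $\{\|\beta\|<R\}$
$$
-\frac{\tilde{\mathcal R}(\beta)}{4t}+\frac c{16}\|b\|^2\le\frac{1-\theta}2\int\dot b_m^2+CQ^2\|b-b_m\|^2 .
$$
The two terms on the right are independent. The variable $\int\dot b_m^2$ is chi-squared with $m-1$ degrees of freedom, and $\|b-b_m\|^2$ is the maximum of $m$ copies of $\|b\|^2/m$. The exponential of the right side therefore has mean at most $2m\,\theta^{-m/2}=e^{O(Q^3\log Q)}$. This proves (6.8). ∎

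*Proof of Proposition 6.1.* By (3.1) and Lemma 6.4 (with $r=0$ in the case of two cuts), $d\le(\bar L+o(1))W$. If $\gamma$ is a minimizer in (3.1), then $\int\dot\gamma^2$, $x^2e^{-2\max\gamma}$ and $y^2e^{2\min\gamma}$ are all at most $d^2$. So every limit point of $\gamma/W$ is a zigzag, and $\gamma$ eventually lies in a tube.

*One cut.* By the preceding remark, $d^2$ is the least of the values $S_*$ for the one or two zigzags. The table gives $L=2W-z+O(1)$ for $\chi^\downarrow$ and $L=2W+z+O(1)$ for $\chi^\uparrow$. This yields (6.1), and $e^{(\pm z-L)/2}\asymp e^{-W}$ in both cases. Lemmas 6.2–6.4 now give
$$
p_t\asymp t^{-3/2}We^{-W-d^2/4t}.
$$
Either $z\to\infty$, or both $e^{-z/2}x$ and $e^{z/2}y$ tend to infinity. So $\sigma=1$ eventually, and (4.4) holds.

*Two cuts.* Put $\varphi=\sqrt{S_*}$. For a fixed path, the minimum of $\Psi$ over $r$ is $x^2/a^++y^2/a^-$, attained at a unique $r\in[0,e^zy]$. Thus $d=\min_r\varphi$, and the minimum points correspond bijectively to the minimizing geodesics. We have
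$$
L=\log x^2-z+\psi(r),\qquad\psi(r)=\log(1+r^2)+\log\big(1+(y-e^{-z}r)^2\big).
$$
The inequality $1+(s+s')^2\le2(1+s^2)(1+s'^2)$ and the convolution rule for Cauchy densities give
$$
\psi(r)-\psi(0)\ge\log\frac{1+r^2}{2(1+e^{-2z}r^2)}\ge-\log2,\qquad\int_{\mathbb R}e^{\psi(0)-\psi}\,dr\lesssim1.\tag{6.9}
$$
Hence $d=L(0)+O(1)=2W-z+O(1)$. Taking $t=1$ and an arbitrary sequence with $W\to\infty$, we have now proved (6.1) on all of $G$.

Since $(S_*-d^2)/4t\asymp\nu(\varphi-d)$, Lemmas 6.2–6.4 bound $p_t$ above and below by constant multiples of
$$
t^{-2}W^{3/2}e^{-W-d^2/4t}\,I(\lambda),\qquad I(\lambda)=\int_{|r|\le e^{\varepsilon W}}e^{-\lambda(\varphi-d)}\,dr,
$$
for two values $\lambda\asymp\nu$. We must show that $I(\lambda)\asymp\lambda^{-1/2}(\sigma+\lambda^{-1/2})^{-1/2}$. By (6.9), any region on which $\varphi-d\ge c>0$ contributes $O(e^{-c\lambda})$. There are three possibilities.

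(a) *$z\to\infty$.* By (6.9), only a bounded interval matters. On it, $\psi-\psi(0)\to\log(1+r^2)$ in $C^2$.

(b) *$z\to z_0$ and $y\to\infty$.* Only bounded intervals about $0$ and $e^zy$ matter. In the local variable $s$, the limits of $\psi-\psi(0)$ on them are $\log(1+s^2)$ and $2z_0+\log(1+e^{-2z_0}s^2)$.

(c) *$(y,z)\to(y_0,z_0)$.* The limit of $e^\psi$ is a quartic with roots $\pm i$ and $e^{z_0}(y_0\pm i)$. It has a degenerate minimum only if these roots form a square, which happens only for $(y_0,z_0)=(2,0)$.

Apart from this last exception, all limiting minima are nondegenerate, so $I(\lambda)\asymp\lambda^{-1/2}$. In the same cases $\sigma\asymp1$ by Lemma 3.2(3), as required.

Finally suppose $(y,z)\to(2,0)$, and use the centered variable $s=r-y/2$. For $z=0$, time reversal shows that $\varphi$ is even in $s$, and
$$
\psi=\log\big((1+y^2/4)^2+(2-y^2/2)s^2+s^4\big).
$$
At $(s,y,z)=(0,2,0)$ we find $\psi_{ss}=0$, $\psi_{ssss}=6$, $\psi_{ssy}=-1$ and $\psi_{sz}=1$.

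By the $C^5$ convergence in Lemma 6.4, the equation $\varphi_{ss}=0$ at $s=z=0$ defines a curve $y=y_c(x)$. Here $y_c\to2$, and the derivative of $y_c$ in $\log x$ is bounded. For $z=0$ and $y$ near $2$, the function $\varphi$ has one minimum point if $y\le y_c$ and two if $y>y_c$. By Lemma 3.2(3), this curve is an arc of $\Gamma$. Hence $\sigma\asymp|y-y_c(x)|+z^{2/3}$.

Lemma 5.2, applied to $\varphi-\log x^2$ with $a=y-y_c(x)$, now gives the required estimate of $I(\lambda)$. ∎

## 7. Path decomposition

**Proposition 7.1.** *For each $c_0>0$, Theorems 4.1 and 4.2 hold in the region $t\ge c_0W$.*

Here we run the height path $B$ on $[0,t]$, so that its generator is $\partial^2$. Write
$$
\max B=z+i,\qquad\min B=-j,\qquad w=z+i+j,
$$
$$
R^+=\int_0^te^{-2(z+i-B)},\qquad R^-=\int_0^te^{-2(B+j)} .
$$
The integrand of (4.1) becomes
$$
F=\frac{e^{-w}}{4\pi\sqrt{R^+R^-}}\exp\Big(-\frac{x^2e^{-2z-2i}}{4R^+}-\frac{y^2e^{-2j}}{4R^-}\Big).\tag{7.1}
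$$
We first estimate the density $f(i,j)$ of $(i,j)$ under $\mathbf W_t$, and then the conditional moments of $R^\pm$.

We use the classical decomposition of a diffusion bridge at its extremes (see [PY], applied twice). Given the extremes and their times, the three pieces of the path are independent bridges of Brownian motion killed outside $[-j,z+i]$. Endpoints on the boundary are understood as limits.

After scaling to $w=1$ and $T=t/w^2$, the three durations are weighted by densities $\mu_\alpha$, $\mu_*$, $\mu_\beta$, whose Laplace transforms at $\lambda^2$ are
$$
\frac{\sinh\lambda\alpha}{\sinh\lambda},\qquad\frac{\lambda}{\sinh\lambda},\qquad\frac{\sinh\lambda\beta}{\sinh\lambda}.
$$
Here $(\alpha,\beta)=(z+i,z+j)/w$ if the minimum comes first, and $(\alpha,\beta)=(j,i)/w$ otherwise. Thus $f$ is the sum, over the two orders, of $w^{-3}(\mu_\alpha*\mu_**\mu_\beta)(T)$. This formula also follows by differentiating the killed resolvent $\sinh(\lambda i)\sinh(\lambda j)/(\lambda\sinh\lambda w)$ in $i$ and $j$.

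**Lemma 7.2.** *We have*
$$
f(i,j)\asymp w^2t^{-5/2}\,e^{-(2w-z)^2/4t}\prod_{s=i,j}\min\Big\{1,\frac{w(z+s)}t\Big\}\qquad(t\lesssim w^2),\tag{7.2}
$$
$$
f(i,j)\asymp w^{-5}\,e^{-\pi^2t/w^2}\prod_{s=i,j}(z+s)\Big(1+\frac{ts}{w^3}\Big)\qquad(t\gtrsim w^2).\tag{7.3}
$$

*Proof.* Put $D=\mu_\alpha*\mu_**\mu_\beta$ and $\ell=3-\alpha-\beta\in[1,3]$. Expanding the Laplace transform in exponentials gives
$$
D(T)=4\sum_{n\ge0}\binom{n+2}2\int_0^{2\alpha}\!\!\int_0^{2\beta}(\partial_\xi^4N)(\ell+2n+r+r',T)\,dr'\,dr .
$$
For $\xi\ge1$ and $T\le T_0$, with $T_0$ small, we have $\partial_\xi^4N\asymp(\xi/T)^4N$. The term $n=0$ then dominates, and
$$
D(T)\asymp T^{-5/2}\min\{1,\alpha/T\}\min\{1,\beta/T\}\,e^{-\ell^2/4T}.\tag{7.4}
$$

The density $\mu_\alpha$ is that of the exit time from $(0,1)$ through $1$, starting at $\alpha$. Its mass on $[0,T_0/3]$ is $\asymp\alpha$, and $\mu_\alpha(s)\asymp\alpha(1-\alpha)e^{-\pi^2s}$ for $s\ge T_0/3$. Also $\mu_*(s)\lesssim e^{-\pi^2s}$ for all $s$, with comparability for $s\ge T_0/3$. So for $T\ge T_0$,
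$$
D(T)\asymp\alpha\beta\,\big(1+(1-\alpha)T\big)\big(1+(1-\beta)T\big)\,e^{-\pi^2T}.\tag{7.5}
$$
For the lower bound, restrict the first and last durations to $[0,T/3]$.

Both (7.4) and (7.5) are $\asymp\alpha\beta$ when $T\asymp1$. In both, the order with the minimum first gives the larger expression. Rescaling proves the lemma. ∎

**Lemma 7.3.** *For each integer $k\ge1$,*
$$
\mathbb E\big[(R^\pm)^k\mid i,j\big]\lesssim_k(1+t/w^3)^k,\qquad\mathbb E\big[1/R^\pm\mid i,j\big]\lesssim1+(1+w)/t .
$$

*Proof.* If $w<1$ then $R^\pm\asymp t$, so assume $w\ge1$. We use twice the fact that bridges of a one-dimensional diffusion increase stochastically with their endpoints.

Let $X$ be any bridge of duration $s\le t$ of Brownian motion killed outside $[0,w]$. The quantity $\mathbb Ee^{-2X_\tau}$ is largest when both endpoints are $0$. In that case the sine expansion and the inequality $|\sin r|\le|r|$ bound the density of $X_\tau$ at $r$ by $r^2J(\tau)J(s-\tau)/J(s)$, where
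$$
J(\tau)=\frac2w\sum_{n\ge1}\Big(\frac{\pi n}w\Big)^2e^{-\pi^2n^2\tau/w^2}\asymp(\tau^{-3/2}+w^{-3})\,e^{-\pi^2\tau/w^2}.
$$
Hence
$$
\mathbb Ee^{-2X_\tau}\lesssim\min\big\{1,\ \min(\tau,s-\tau)^{-3/2}+w^{-3}\big\},
$$
and so $\mathbb E\int_0^se^{-2X}\lesssim1+t/w^3$. This bound is uniform in the endpoints and the duration. By the Markov property, the $k$th moment is at most $k!$ times its $k$th power. Summing over the three pieces proves the first assertion.

For the second, let $s$ be the duration of the middle piece. Viewed from either extreme, this piece is a bridge $X$ from $0$ to $w$. It is a limit of three-dimensional Bessel bridges conditioned to stay below $w$. Given the value at one time, the probability of staying below $w$ decreases in that value. So $X_\tau$ is stochastically dominated by the norm of a three-dimensional Brownian bridge from $0$ to a point of norm $w$.

It follows that $\mathbb Ee^{2X_\tau}\lesssim1$ for $\tau\le\tau_0:=\min\{1,s/w\}$. By the Cauchy–Schwarz inequality, $1/R^\pm\le\tau_0^{-2}\int_0^{\tau_0}e^{2X}$. Given $s$, its mean is therefore $\lesssim1+w/s$.

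It remains to show that $\mathbb E[w^2/s\mid i,j]\lesssim1+1/T$. This amounts to replacing $\mu_*(s)$ by $\mu_*(s)/s$ in $D$. For $T\ge1$, the upper bound in (7.5) is unchanged, because $\mu_*(s)/s\lesssim e^{-\pi^2s}$. For $T\le1$, the bound $\mu_*(s)\lesssim s^{-5/2}e^{-1/4s}$ gives
$$
\mu_*(s)/s\le20\,T^{-1}\mu_*(s)+Ce^{-4/T}.
$$
The last term contributes $O(\alpha\beta e^{-4/T})$, which is $O(D(T))$ by (7.4). ∎

*Proof of Proposition 7.1.* We use $\omega=\max\{W,w_*\}$ in both ranges of $t$. Note that $\omega\lesssim t\lesssim\omega^3$. The right sides of (4.2) and (4.3) are $\gtrsim e^{-K\omega}$ for some $K=K(c_0)$. We shall use the elementary bound
$$
\exp\Big(-\frac{x^2e^{-2z-2i}}{4R^+}\Big)\lesssim_k(1+R^+)^k\,e^{-2k(u-i)_+}\tag{7.6}
$$
and its analogue for $y$, $j$, $v$.

We first discard the paths outside a band $c_1\omega\le w\le C_1\omega$. By (7.1) and the negative moment bound, paths with $w>C_1\omega$ contribute $O(e^{-K\omega})$ if $C_1$ is large.

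For $w<c_1\omega$, where $c_1\le1/2$, we use $R^\pm\le t$ and $e^{w}\sqrt{R^+R^-}\ge t$. If $\omega=W$, then (7.6) gives $F\lesssim_k t^{2k}e^{-kW}$, which is $O(e^{-K\omega})$ for $k>K$. If $\omega=w_*$, we use $F\lesssim1$ and the Dirichlet eigenvalue of $[-c_1\omega,c_1\omega]$, which gives
$$
\mathbf W_t(w<c_1\omega)\lesssim e^{-\omega/(16c_1^2)} .
$$
For small $c_1$ this is again $O(e^{-K\omega})$.

In the band, all the moments in Lemma 7.3 are bounded. So (7.1), (7.6) and Hölder's inequality give, for every $k$,
$$
\mathbb E[F\mid i,j]\lesssim_k e^{-w}\,e^{-2k(u-i)_+-2k(v-j)_+}.
$$
By Markov's inequality, both $R^\pm$ lie in a fixed compact subset of $(0,\infty)$ with conditional probability at least $1/2$. Hence also $\mathbb E[F\mid i,j]\gtrsim e^{-w}$ when $i\ge u$ and $j\ge v$.

For $w\asymp\omega$, the exponents in Lemma 7.2 are Lipschitz in $w$. Therefore
$$
f(i,j)\lesssim e^{K'(w'-w)}f(i',j')\qquad\text{whenever } i\le i',\ j\le j',\ w\asymp w'\asymp\omega .
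$$
Take $2k>K'+1$. We compare each $i<u$ with $i'\in[u,u+1]$, and each $j<v$ with $j'\in[v,v+1]$. This shows that, up to $O(e^{-K\omega})$ in the upper bound, $p_t(g)$ lies between constant multiples of two integrals of the form
$$
\mathcal J=\iint_{i\ge u,\ j\ge v,\ c_1\omega\le w\le C\omega}e^{-w}f(i,j)\,di\,dj ,
$$
where $C$ is a large constant.

Suppose $t\le W^2$. Then $\omega\asymp W$ and (7.2) applies. The integrand decreases at least exponentially in $w$, apart from factors of polynomial growth. So $\mathcal J$ is comparable to the value of the integrand at $(i,j)=(u,v)$. By (6.1) and the boundedness of $\nu$, we may replace $(2W-z)^2/4t$ by $d^2/4t$. This gives (4.2), whose factor involving $\sigma$ is $\asymp1$ here.

Suppose $t\ge W^2$. Then $\omega\lesssim\sqrt t$ and (7.3) applies. Integrating first with $w$ fixed gives
$$
\mathcal J\asymp\omega^{-5}\int P(w-W)\,e^{-\Phi(w)}\,dw,\qquad\Phi(w)=w+\frac{\pi^2t}{w^2},
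$$
where the integral runs over $w\ge W$ in the band. Since $\Phi'(w)=1-(w_*/w)^3$, we have there
$$
\Phi(w)-\Phi(\omega)\asymp\frac{|w-\omega|\,(\omega-w_*+|w-\omega|)}{\omega}.
$$
The right side is bounded on $[\omega,\omega+\delta]$, and it is at least $|w-\omega|/\delta-1$ everywhere. The function $P$ is increasing, and $P(sr)\le s^5P(r)$ for $s\ge1$. The integral is therefore comparable to $\delta P(\omega-W+\delta)e^{-\Phi(\omega)}$, which gives (4.3). ∎

Propositions 5.1, 6.1 and 7.1 together prove Theorems 4.1 and 4.2.

## 8. Conclusion

It is natural to ask for the same precision on the groups $\mathrm{Sol}(p,q)$ of [BSW], and on solvable groups of higher rank. Sections 6 and 7 rest mainly on the two hyperbolic projections and on the height being one-dimensional. They may therefore extend to $\mathrm{Sol}(p,q)$, given a substitute for Theorem 3.1.

In higher rank, the range of the height is replaced by a polytope containing the path, and the two zigzags by shortest tours of its faces. No formula as explicit as the one behind Lemma 7.2 seems to be available there.

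## References

[AJ] J.-Ph. Anker and L. Ji, Heat kernel and Green function estimates on noncompact symmetric spaces, *Geom. Funct. Anal.* 9 (1999), 1035–1091.

[AO] J.-Ph. Anker and P. Ostellari, The heat kernel on noncompact symmetric spaces, in *Lie Groups and Symmetric Spaces*, Amer. Math. Soc. Transl. Ser. 2, vol. 210, 2003, 27–46.

[BSW] S. Brofferio, M. Salvatori and W. Woess, Brownian motion and harmonic functions on Sol(p,q), *Int. Math. Res. Not.* (2012); arXiv:1105.4430.

[CS] M. P. Coiculescu and R. E. Schwartz, The spheres of Sol, *Geom. Topol.* 26 (2022); arXiv:1911.04003.

[CGP] T. Coulhon, A. Grigor'yan and C. Pittet, A geometric approach to on-diagonal heat kernel lower bounds on groups, *Ann. Inst. Fourier* 51 (2001), 1763–1827.

[DM] E. B. Davies and N. Mandouvalos, Heat kernel bounds on hyperbolic space and Kleinian groups, *Proc. London Math. Soc.* 57 (1988), 182–208.

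[Fe] T. Ferragut, Geodesics and visual boundary of horospherical products, arXiv:2009.04698.

[Li] H.-Q. Li, Estimations asymptotiques du noyau de la chaleur sur les groupes de Heisenberg, *C. R. Math. Acad. Sci. Paris* 344 (2007), 497–502.

[Mo] S. A. Molchanov, Diffusion processes and Riemannian geometry, *Russian Math. Surveys* 30 (1975), 1–63.

[NS] R. W. Neel and L. Sacchelli, Uniform, localized asymptotics for sub-Riemannian heat kernels, their logarithmic derivatives, and associated diffusion bridges, arXiv:2012.12888.

[PY] J. Pitman and M. Yor, Decomposition at the maximum for excursions and bridges of one-dimensional diffusions, in *Itô's Stochastic Calculus and Probability Theory*, Springer, 1996, 293–310.

[Re] D. Revelle, Heat kernel asymptotics on the lamplighter group, *Electron. Commun. Probab.* 8 (2003), 142–154.

[Sc] M. Schilder, Some asymptotic formulas for Wiener integrals, *Trans. Amer. Math. Soc.* 125 (1966), 63–85.

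[VSC] N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, *Analysis and Geometry on Groups*, Cambridge University Press, 1992.

[Wa] F. W. Warner, The conjugate locus of a Riemannian manifold, *Amer. J. Math.* 87 (1965), 575–604.
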